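\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\Z}{{\bf Z}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\F}{{\bf F}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\qed}{\hfill$\blacksquare$\bigskip}

\title{On the actions of unitriangular groups on manifolds
\thanks{A.M.S. classification 57S17, 55N91, 20D15}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

{\bf R\'esum\'e.} Soit $U_m(\Z/n)$ le groupe des matrices
unitriangulaires d'ordre $m$ modulo $n$. Les groupes $U_3(\Z/n)$ agissent
tous fid\`element sur une m\^eme vari\'et\'e compacte. Nous montrons que,
sur une vari\'et\'e diff\'erentiable compacte donn\'ee, $U_4(\Z/n)$ n'agit
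fid\`element que pour un nombre fini de valeurs de $n$. Pour $n$ premier,
nous obtenons une borne explicite, valable aussi pour les actions
continues.

\medskip
{\bf Abstract.} Let $U_m(\Z/n)$ be the group of unitriangular $m\times m$
matrices modulo $n$. The groups $U_3(\Z/n)$ all act faithfully on one
compact manifold. We show that a given compact smooth manifold admits a
faithful smooth action of $U_4(\Z/n)$ for only finitely many $n$. For prime
$n$ we obtain an explicit bound, which holds for continuous actions on any
topological manifold with finitely generated homology.

Thus a family of finite nilpotent groups of bounded rank and bounded class
need not act on a common compact manifold, and the realization theorem
known in class 2 fails in class 3.

\section{Introduction.}

This paper is concerned with a problem which has grown out of questions of
Ghys and of Mundet i Riera: which families of finite groups can act
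faithfully on one and the same compact manifold $M$?

Two general restrictions are known. By a theorem of Mann and Su \cite{MS},
the elementary abelian groups acting on $M$ have bounded rank. By a theorem
of Csik\'os, Pyber and E.~Szab\'o \cite{CPS2}, every finite group acting on
$M$ has a nilpotent subgroup of bounded index. In the second statement
``nilpotent'' cannot be replaced by ``abelian'': following a construction
of Zarhin \cite{Za} with theta groups, the same authors had shown in
\cite{CPS1} that infinitely many Heisenberg groups
\begin{equation}\label{heis}
0\longrightarrow \Z/n\longrightarrow U_3(\Z/n)\longrightarrow
(\Z/n)^2\longrightarrow 0
\end{equation}
act on a single manifold. This was extended by Mundet i Riera \cite{Mu} and
then by D.~R.~Szab\'o \cite{Sz}, who proved that all the finite nilpotent
groups of class at most 2 and of bounded rank act on a single compact
manifold.

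It is natural to ask whether nilpotency and bounded rank are the only
restrictions, at least when the class is bounded. For birational
automorphisms of a complex variety they are not, since Guld \cite{Gu} has
shown that only class 2 occurs, up to bounded index. For manifolds we know
of no result in the literature which excludes a family of nilpotent groups
of bounded rank and bounded class. The obvious test is the family which
comes after (\ref{heis}), namely the groups $U_4(\Z/n)$. They have class 3,
and each of their subgroups is generated by at most six elements.

We show that the answer is negative. {\em A compact smooth manifold admits
a faithful smooth action of $U_4(\Z/n)$ for only finitely many $n$}
(Thm.~\ref{smooth}). For prime $n$ neither smoothness nor compactness is
needed (Thm.~\ref{main}, Cor.~\ref{cor}): {\em if $M$ is a topological
manifold with finitely generated homology and $U_4(\Z/p)$ acts faithfully
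on it, then either $H_*(M;\Z)$ has $p$-torsion or}
\begin{equation}\label{bound}
p\leq\max\,\{\,4(\dim M+1)^2,\ 1+\max_i b_i(M)\,\}.
\end{equation}
Hence infinitely many of the groups $U_m(\Z/n)$, for a fixed $m$, act
smoothly and faithfully on a common compact manifold if and only if
$m\leq 3$. The obstruction comes from a configuration of five elements
(Def.~\ref{system}), which is also present in the Sylow $p$-subgroups of
all the Chevalley groups of characteristic $p\geq5$, apart from those of
type $A_1$, $A_2$, $B_2$. We do not obtain a complete description of the
families that act (cf.\ Rem.~\ref{last}).

The proof runs as follows. When $n$ is large with respect to the dimension,
the cochains of a space with an action of $(\Z/n)^3$ behave like those of a
space with an action of a torus. They therefore have a minimal model whose
differential $\partial$ is a matrix of polynomials in three variables
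$a_1,a_2,b$, where $b$ corresponds to the centre of $U_4$. Two commuting
elements of $U_4$ act on the model through the substitutions
$b\mapsto b+a_i$. Comparing orders of vanishing in $b$, we find that
$\partial$ is zero on the $b$-axis, and this is incompatible with a
faithful action of the centre.

Models of this kind are a classical tool in transformation groups, see
Carlsson \cite{Ca} and Allday--Puppe \cite{AP}; for the use of Koszul
complexes to pass from group algebras to exterior algebras, see also
\cite{ABIM}. The idea of differentiating a relation of least order goes
back to Blanchard \cite{Bl}. The new points are the equivariant truncation
of Prop.~\ref{model} and Lemma~\ref{key}, where we use the homotopy which
makes the two substitutions commute.

\section{Some background on groups acting on complexes.}

Manifolds are connected and second countable, and they may have a boundary.
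Differentials have degree $+1$, and $\tau_{\leq j}C$ is the canonical
truncation of a complex $C$. If a finite group $G$ acts on $C$, we write
$H^*(G;C)$ for the hypercohomology. For the singular cochains of a
$G$-manifold $X$ this is the Borel cohomology $H^*_G(X)$, which vanishes
above $\dim X$ if the action is free. We use the following standard facts.

\begin{itemize}
\item[(F1)] (Minkowski.) The automorphisms of finite order of a finitely
generated abelian group have bounded order, and $GL_r(\Q)$ has no element
of prime order $p>r+1$.

\item[(F2)] (\cite{FHT}, \S6.) Every dg module over a dg algebra has a
semifree resolution. If $F$ is semifree, then ${\rm Hom}(F,-)$ and
$-\otimes F$ preserve quasi-isomorphisms.

\item[(F3)] (Eagon--Northcott \cite{EN}.) The ideal $(z_1,z_2,z_3)^m$ of
$\Z[z_1,z_2,z_3]$ has a graded free resolution whose $t$-th term is
generated in degree $m+t$.

\item[(F4)] (Perturbation lemma, \cite{Cr}.) Let $(V,d)$ be a complex over
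a field, with cohomology $H$. Let $D=d+\epsilon$ have total degree 1 and
satisfy $D^2=0$, where $\epsilon$ is a power series without constant term
in some variables of degree 2, with coefficients in ${\rm End}(V)$. Then
there are power series $\partial,\Phi,\Psi,\Theta$, of total degrees
$1,0,0,-1$ and with coefficients in ${\rm End}(H)$, ${\rm Hom}(H,V)$,
${\rm Hom}(V,H)$, ${\rm End}(V)$ respectively, such that
\[
D\Phi=\Phi\partial,\qquad \Psi D=\partial\Psi,\qquad \Psi\Phi=1,\qquad
\Phi\Psi=1+D\Theta+\Theta D .
\]
The constant terms of $\Phi$ and $\Psi$ induce the identity of $H$. The
series $\partial$ has no constant term, and its linear part is induced by
that of $\epsilon$.

\item[(F5)] (Smith theory, \cite{Bo}, Ch.~V.) Let a group of prime order
$p$ act nontrivially on a topological manifold $M$ without boundary. The
fixed set is locally connected, and each of its components is a cohomology
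manifold over $\F_p$ of dimension less than $\dim M$. If a component $F$
has codimension $c$, then by duality the local cohomology sheaves
${\cal H}^i_F(\F_p)$ vanish for $i\neq c$, and ${\cal H}^c_F(\F_p)$ is
locally constant of rank one on $F$.
\end{itemize}

\begin{Definition}\label{system}
A {\rm Heisenberg system of order $n$} in a finite group $G$ consists of
commuting elements $g_1,g_2,g_3$ and of commuting elements $s_1,s_2$, such
that $g_1^n=g_2^n=1$, the element $g_3$ has order $n$, and
\begin{equation}\label{rel}
s_ig_is_i^{-1}=g_ig_3,\qquad s_ig_js_i^{-1}=g_j\quad(j\neq i).
\end{equation}
The system is {\rm deep} if $g_1$ and $g_2$ belong to $[G,G]$. We always
put $Z=\langle g_3\rangle$.
\end{Definition}

If $E_{ij}$ are the matrix units, a deep Heisenberg system of order $n$ in
$U_4(\Z/n)$ is given by
\begin{equation}\label{std}
g_1=1+E_{24},\quad g_2=1+E_{13},\quad g_3=1+E_{14},\quad
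s_1=1+E_{12},\quad s_2=1-E_{34}.
\end{equation}

The condition of being deep is used through a secondary operation. Let $R$
be a commutative ring in which $n=0$, and let $g$ be an automorphism of a
complex $C$ of $R$-modules, with $g^n=1$, which is the identity on
$H^*(C)$. Given a cocycle $v$, choose $w$ such that $dw=gv-v$ and set
\begin{equation}\label{iota}
\iota(g)[v]=[\,w+gw+\cdots+g^{n-1}w\,].
\end{equation}
This defines a map $\iota(g):H^j(C)\to H^{j-1}(C)$, natural in $C$. It
plays the role of the contraction with the generator of a circle action.

\begin{Lemma}\label{comm}
Let a finite group $G$ act on a complex $C$ of abelian groups, trivially on
$H^*(C)$. Let $g\in[G,G]$ satisfy $g^n=1$, let $v\in C^j$ be a cocycle and
let $dw=gv-v$. Then the class of $w+gw+\cdots+g^{n-1}w$ is the sum of an
element of $nH^{j-1}(C)$ and of a torsion element.
\end{Lemma}

{\sc Proof.} For every $h\in G$ choose $w_h$ with $dw_h=hv-v$, taking
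$w_g=w$. The classes $c(h,h')=[w_h+hw_{h'}-w_{hh'}]$ form a 2-cocycle of
$G$ with values in the trivial module $H^{j-1}(C)$. As $G$ is finite, there
is a map $\varphi:G\to H^{j-1}(C)\otimes\Q$ such that
$c(h,h')=\varphi(h)+\varphi(h')-\varphi(hh')$ rationally. Modulo the image
of $H^{j-1}(C)$, the map $\varphi$ is a homomorphism to an abelian group,
so $\varphi(g)$ lies in that image. Finally
\[
[\,w+gw+\cdots+g^{n-1}w\,]=\sum_{t=0}^{n-1}c(g^t,g),
\]
and the right hand side is rationally equal to $n\varphi(g)$. \qed

\section{The linear model of a complex.}

We now replace the elements $g_j$ of a Heisenberg system by operators of
degree $-1$, on which $s_1$ and $s_2$ act linearly.

\begin{Definition}\label{lin}
A {\rm linear complex} over a commutative ring $R$ is a complex $(V,d)$ of
$R$-modules with operators $e_1,e_2,e_3$ of degree $-1$ and with commuting
automorphisms $s_1,s_2$. The $e_j$'s are required to have square zero, to
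anticommute with each other and with $d$, and to satisfy
\begin{equation}\label{linrel}
s_ie_is_i^{-1}=e_i+e_3,\qquad s_ie_js_i^{-1}=e_j\quad(j\neq i).
\end{equation}
We denote by $K^*(V)$ the cohomology of $(V[[b]],\,d+be_3)$, where $b$ has
degree 2 and the part of degree $i$ of $V[[b]]$ is
$\prod_{l\geq0}V^{i-2l}b^l$.
\end{Definition}

Linear complexes are the dg modules over the algebra
$\Lambda_R(e_1,e_2,e_3)\rtimes\Z^2$. A quasi-isomorphism between two of
them induces an isomorphism on $K^*$, as one sees by working modulo $b^l$
and passing to the limit. Taking constant terms gives an exact sequence
\begin{equation}\label{gysin}
K^{i-2}(V)\stackrel{b}{\longrightarrow}K^i(V)\longrightarrow H^i(V)
\longrightarrow K^{i-1}(V).
\end{equation}

\begin{Proposition}\label{model}
Let $G$ be a finite group with a Heisenberg system of order $n$, and let
$C$ be a complex of $R[G]$-modules. Assume that $H^*(C)$ is concentrated in
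degrees $0,\ldots,k$, that the $g_j$'s act trivially on it, and that
\begin{equation}\label{binom}
\binom{n}{t}=0\ \mbox{ in } R\qquad\mbox{for }1\leq t\leq N=(k+1)^2 .
\end{equation}
Then there is a linear complex $V$ over $R$, zero in negative degrees, with
a nilpotent endomorphism $z$ of degree $0$ commuting with $d$ and with the
$e_j$'s, such that:
\begin{itemize}
\item[a)] $V$ is isomorphic to $C$ in the derived category of $R$-modules.
The induced isomorphism $H^*(V)\cong H^*(C)$ commutes with $s_1,s_2$ and
takes $e_j$ to $-\iota(g_j)$.
\item[b)] There are exact sequences
\begin{equation}\label{les}
K^{i-1}(V)\stackrel{z}{\longrightarrow}K^{i-1}(V)\longrightarrow H^i(Z;C)
\longrightarrow K^i(V)\stackrel{z}{\longrightarrow}K^i(V).
\end{equation}
\item[c)] For every $j$, statements a) and b) also hold for the subcomplex
$\tau_{\leq j}V$ and for $\tau_{\leq j}C$.
\end{itemize}
\end{Proposition}

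{\sc Proof.} Let $B=R[x_1^{\pm1},x_2^{\pm1},x_3^{\pm1}]$, let $J$ be the
ideal generated by the elements $x_j-1$, and set
$\nu_j=1+x_j+\cdots+x_j^{n-1}$. Since
$\nu_j=\sum_{t\geq1}\binom{n}{t}(x_j-1)^{t-1}$, assumption (\ref{binom})
gives $\nu_j\in J^N$.

Let $U=B\otimes\Lambda(e_1,e_2,e_3)$ be the Koszul dg algebra with
$\deg e_j=-1$ and $de_j=x_j^n-1$. For $i=1,2$ we let $s_i$ act on $U$ by
\[
x_i\mapsto x_ix_3,\qquad e_i\mapsto e_i+x_i^ne_3,
\]
the other generators being fixed. These two automorphisms commute with each
other and with $d$, so we can form the dg algebra $U\rtimes\Z^2$. It acts
on $C$, with $x_j$ acting as $g_j$ and $e_j$ as zero. Choose a semifree
resolution $F\to C$ over $U\rtimes\Z^2$. Then $F$ is also semifree over
$B$, so that $J^mF=J^m\otimes_BF$ computes $J^m\otimes^{\bf L}_BC$. In
particular $H^i(J^mF)=0$ for $i>k$.

We claim that
\begin{equation}\label{ghost}
H^i(J^{m+k+1}F)\longrightarrow H^i(J^mF)\quad\mbox{is zero for all }i
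\mbox{ and all }m\geq0 .
\end{equation}
The resolutions (F3) give free resolutions of the ideals $J^m$ over $B$,
with $z_j=x_j-1$. For degree reasons the inclusion $J^{m+1}\subset J^m$
lifts to a map of resolutions whose entries are linear forms in the
$z_j$'s. As $J$ annihilates $H^j(C)$, the maps
${\rm Tor}^B_*(J^{m+1},H^j(C))\to{\rm Tor}^B_*(J^m,H^j(C))$ are zero. Now
the truncations of $C$ induce a filtration of $H^i(J^mF)$ with $k+1$ steps,
whose quotients are subquotients of ${\rm Tor}^B_{j-i}(J^m,H^j(C))$,
$0\leq j\leq k$. Each inclusion $J^{m+1}\subset J^m$ lowers this filtration
by one step, and (\ref{ghost}) follows.

Put $m_i=0$ for $i<0$, $m_i=(k+1)(i+1)$ for $0\leq i\leq k$ and $m_i=N$ for
$i>k$. We define a subcomplex $I\subset F$ by
\[
I^i=J^{m_i}F^i+d\,(J^{m_{i-1}}F^{i-1}).
\]
Every cocycle in $J^{m_i}F^i$ belongs to $d(J^{m_{i-1}}F^{i-1})$. This
follows from $H^i(F)=0$ for $i<0$, from (\ref{ghost}) for $0\leq i\leq k$,
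and from $H^i(J^NF)=0$ for $i>k$. Hence $I$ is acyclic. It is clearly
stable under $B$, $s_1$ and $s_2$. It is also stable under $e_j$, because
the sequence $m_i$ is nondecreasing and $e_jdv=(x_j^n-1)v-d(e_jv)$.

Set $V=F/I$ and $z=x_3-1$. We have quasi-isomorphisms
\begin{equation}\label{zigzag}
C\longleftarrow F\longrightarrow V
\end{equation}
of dg modules over $U\rtimes\Z^2$. The complex $V$ is zero in negative
degrees and it is annihilated by $J^N$. So $z$ is nilpotent, and on $V$ we
have $\nu_j=0$ and $x_j^n=1$. This shows that $V$ is a linear complex.

On the cohomology of each of the three modules (\ref{zigzag}) consider the
operation
\[
[v]\mapsto[e_jv-\nu_jw],\qquad\mbox{where } dw=(x_j-1)v .
\]
It is well defined, since $\nu_j$ acts on the cohomology as $n=0$, and it
commutes with the maps (\ref{zigzag}). It equals $-\iota(g_j)$ for $C$ and
$e_j$ for $V$. This proves a).

For b), let $U_3\subset U$ be the subalgebra generated by $x_3^{\pm1}$ and
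$e_3$. Let $L$ be the semifree $U_3$-module with basis $y_l,f_l$
($l\geq0$), of degrees $-2l$ and $-2l-1$, and with differential
\[
dy_l=e_3y_{l-1}-\nu_3f_{l-1},\qquad df_l=(x_3-1)y_l+e_3f_{l-1},
\]
where $y_{-1}=f_{-1}=0$; this is Tate's construction \cite{Ta}. As $e_3$ is
zero on $C$, the complex ${\rm Hom}_{U_3}(L,C)$ is the one which computes
$H^*(Z;C)$ from the periodic resolution of a cyclic group. As $\nu_3$ is
zero on $V$, the complex ${\rm Hom}_{U_3}(L,V)$ is, up to the signs of the
basis elements, the mapping fibre of the endomorphism $z$ of
$(V[[b]],d+be_3)$. The two complexes are quasi-isomorphic by (F2), and this
gives (\ref{les}).

Finally $U\rtimes\Z^2$ is zero in positive degrees, so $\tau_{\leq j}$ can
be applied to the diagram (\ref{zigzag}) of dg modules. The last two
paragraphs then prove c). \qed

\section{The obstruction carried by a deep Heisenberg system.}

The main theorems rest on two lemmas. The first one is purely algebraic.

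\begin{Lemma}\label{key}
Let $V$ be a linear complex over a field $\kappa$, with $H=H^*(V)$
concentrated in degrees $0,\ldots,k$. Assume that the characteristic of
$\kappa$ is either zero or greater than $k+1$, that $s_1,s_2$ act on $H$ as
the identity, and that $e_1,e_2$ act on $H$ as zero. Then
$K^*(V)\cong H[b]$ as a graded $\kappa[b]$-module.
\end{Lemma}

{\sc Proof.} Introduce two more variables $a_1,a_2$ of degree 2 and set
\[
D=d+a_1e_1+a_2e_2+be_3 .
\]
For a series $Y$ in $a_1,a_2,b$ we write $Y(b+a_i)$ for the result of
substituting $b+a_i$ for $b$. We have $D^2=0$, and (\ref{linrel}) says that
$s_iD=D(b+a_i)s_i$.

Take $\partial,\Phi,\Psi,\Theta$ as in (F4) and put
$T_i=\Psi(b+a_i)\,s_i\,\Phi$. Then
\begin{equation}\label{chain}
T_i\,\partial=\partial(b+a_i)\,T_i\qquad(i=1,2).
\end{equation}
From $\Phi\Psi=1+D\Theta+\Theta D$ we get
\[
T_1(b+a_2)\,T_2=\Psi(b+a_1+a_2)\,s_1s_2\,\Phi
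+\partial(b+a_1+a_2)\,h_1+h_1\,\partial ,
\]
where $h_1=\Psi(b+a_1+a_2)\,s_1\,\Theta(b+a_2)\,s_2\,\Phi$. The same holds
with the indices exchanged. Since $s_1s_2=s_2s_1$, there is a series $h$
such that
\begin{equation}\label{flat}
T_1(b+a_2)\,T_2-T_2(b+a_1)\,T_1=\partial(b+a_1+a_2)\,h+h\,\partial .
\end{equation}
The series $\partial,T_1,T_2,h$ are homogeneous, with coefficients in
${\rm End}(H)$. By the assumption on $H$ they are polynomials of degree at
most $(k+1)/2$ in $a_1,a_2,b$.

Let $\fa=(a_1,a_2)$ and write
\[
\partial\equiv\partial_0+a_1\partial_1+a_2\partial_2\pmod{\fa^2},\qquad
T_i\equiv t_i\pmod{\fa},
\]
where $\partial_0,\partial_1,\partial_2,t_1,t_2$ are polynomials in $b$. By
(F4), $K^*(V)$ is the cohomology of $(H[b],\partial_0)$. We shall show that
the five polynomials
\begin{equation}\label{five}
\partial_0,\qquad\partial_1,\qquad\partial_2,\qquad t_1-1,\qquad t_2-1
\end{equation}
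are all zero. Their constant terms are the maps induced on $H$ by
$0,e_1,e_2,s_1-1,s_2-1$, so they vanish. Suppose that the polynomials are
not all zero, and let $b^m$ be the highest power of $b$ which divides all
of them. Then $1\leq m\leq(k+1)/2$, and
\begin{equation}\label{small}
\partial\in(b^m)+\fa^2,\qquad T_i-1\in(b^m)+\fa .
\end{equation}

Equation (\ref{chain}) can be written as
\[
(\partial(b+a_i)-\partial)\,T_i=(T_i-1)\,\partial-\partial\,(T_i-1).
\]
By (\ref{small}) the right hand side lies in $(b^m)+\fa^3$, and $T_i$ is
invertible modulo this ideal. Therefore
\[
\partial(b+a_i)-\partial\in(b^m)+\fa^3\qquad(i=1,2).
\]
Denote by a prime the derivative with respect to $b$. In this difference
the coefficient of $a_i$ is $\partial_0'$, while the coefficient of
$a_1a_2$ is $\partial_2'$ for $i=1$ and $\partial_1'$ for $i=2$. So $b^m$
divides $\partial_0'$, $\partial_1'$ and $\partial_2'$.

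Next we reduce (\ref{flat}) modulo $(b^m)+\fa^2$. The right hand side
becomes zero, because
$\partial(b+a_1+a_2)\equiv\partial+(a_1+a_2)\partial_0'\equiv0$. By
(\ref{small}) the left hand side becomes
\[
(T_1+a_2t_1')\,T_2-(T_2+a_1t_2')\,T_1\equiv a_2t_1'-a_1t_2' .
\]
So $b^m$ divides $t_1'$ and $t_2'$ as well.

Thus $b^m$ divides the polynomials (\ref{five}) together with their
derivatives. As $m\neq0$ in $\kappa$, they are all divisible by $b^{m+1}$,
against the choice of $m$. \qed

The second lemma provides the equivariant Thom class of a fixed set. It is
classical in substance (cf.\ \cite{Bo}), and we include the argument since
we assume neither smoothness nor orientability. For a group $Z$ of odd
prime order $p$ we fix a generator $\xi$ of $H^2(Z;\F_p)$.

\begin{Lemma}\label{thom}
Let a finite group $\Gamma$ act on a topological manifold $M$ without
boundary. Let $Z\subset\Gamma$ be a central subgroup of odd prime order
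$p$, which acts nontrivially and fixes a point $x$. Then there are an even
integer $c$, with $0<c\leq\dim M$, and a class
$\theta\in H^c_\Gamma(M;\F_p)$ whose restriction to $H^c_Z(\{x\};\F_p)$ is
$\xi^{c/2}$.
\end{Lemma}

{\sc Proof.} We omit the coefficients $\F_p$. Let $c>0$ be the codimension
of $M^Z$ at $x$, and let $F$ be the union of the components of $M^Z$ of
codimension $c$. By (F5) the set $F$ is $\Gamma$-invariant, it is open and
closed in $M^Z$, and its only nonzero local cohomology sheaf is the rank
one local system ${\cal L}={\cal H}^c_F$.

Let $y\in F$, and let $W$ run over the small $Z$-invariant open
neighbourhoods of $y$. The group $Z$ acts trivially on the line
${\cal L}_y$, so
\[
\varinjlim H^*_Z(W,W\setminus F)=H^{*-c}(Z)\otimes{\cal L}_y,\qquad
\varinjlim H^*_Z(W)=H^*(Z).
\]
The natural $H^*(Z)$-linear map from the first module to the second is
bijective in high degrees, because $Z$ acts freely on $W\setminus F$. It
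follows that $c$ is even and that ${\cal L}_y\to H^c(Z)$ is bijective.
These maps form an isomorphism of ${\cal L}$ with the constant sheaf
$H^c(Z)$, which is $\Gamma$-equivariant since $Z$ is central. So
$\xi^{c/2}$ defines an element of
$H^0(F;{\cal L})^\Gamma=H^c_\Gamma(M,M\setminus F)$, and we take for
$\theta$ its image in $H^c_\Gamma(M)$. \qed

\begin{Theorem}\label{main}
Let $M$ be a topological manifold of dimension $q$ with finitely generated
integral homology. Let $p>4(q+1)^2$ be a prime such that $H_*(M;\Z)$ has no
$p$-torsion. Let $G$ be a finite group which acts continuously on $M$ and
trivially on $H^*(M;\Q)$. Then, for every deep Heisenberg system of order
$p$ in $G$, the element $g_3$ acts on $M$ as the identity.
\end{Theorem}

{\sc Proof.} Passing to the interior, we may assume that $M$ has no
boundary. Let $\Gamma\subset G$ be the subgroup generated by the system;
$Z$ is central in $\Gamma$. We call a complex of $\F_p[\Gamma]$-modules
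{\em admissible} if its cohomology is finite dimensional, is concentrated
in degrees $0,\ldots,2q+1$, has trivial $\Gamma$-action, and is annihilated
by $\iota(g_1)$ and $\iota(g_2)$.

\medskip
{\sc Step I}: if $C$ is admissible, then
\begin{equation}\label{ineq}
\dim H^i(Z;\tau_{\leq j}C)\leq\dim H^i(Z;C)\qquad\mbox{for all }i,j .
\end{equation}

Condition (\ref{binom}) holds for $R=\F_p$, $n=p$ and $k=2q+1$. Let $V$ be
given by Prop.~\ref{model}, and let $V'=\tau_{\leq j}V$. Lemma~\ref{key}
applies to both complexes. So $K^*(V')$ and $K^*(V)$ are free
$\F_p[b]$-modules, finite dimensional in each degree and zero in negative
degrees.

The map $K^*(V')\to K^*(V)$ is injective. Indeed, since $H^*(V')$ injects
in $H^*(V)$, by (\ref{gysin}) an element of the kernel is of the form $bu$.
Then $u$ is again in the kernel, and we conclude by induction on the
degree.

The kernel and the cokernel of an endomorphism of a finite dimensional
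space have the same dimension, so (\ref{les}) gives
\[
\dim H^i(Z;C)=\dim\ker\,(z|K^i(V))+\dim\ker\,(z|K^{i-1}(V)).
\]
The same formula holds for $\tau_{\leq j}C$ and $V'$, and (\ref{ineq})
follows.

\medskip
{\sc Step II}: the complex $C=C^*(M;\F_p)$ is admissible, and $Z$ has a
fixed point.

The $\Z_{(p)}$-module $H^*(M;\Z_{(p)})$ is free of finite rank, and
$H^*(M;\F_p)$ is its reduction modulo $p$. Hence $G$ acts trivially on
both. By Lemma~\ref{comm}, applied to $C^*(M;\Z_{(p)})$, we have
$\iota(g_1)=\iota(g_2)=0$ on $H^*(M;\F_p)$. So $C$ is admissible.

Since $\tau_{\leq0}C=\F_p$, inequality (\ref{ineq}) shows that
$H^i_Z(M;\F_p)\neq0$ for every $i\geq0$. So the action of $Z$ is not free,
and $Z$ fixes a point $x$.

\medskip
{\sc Step III}: the action of $Z$ is trivial.

Assume that it is not, and take $\theta$ and $c\leq q$ as in
Lemma~\ref{thom}. Choose a multiple $l$ of $c$ with $q+3\leq l\leq2q+2$.
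The class $\theta^{l/c}$ is a morphism $\F_p[-l]\to C$ in the derived
category of $\F_p[\Gamma]$-modules; let $C'$ be its cone. Then
$\tau_{\leq q}C'\cong C$, and the only other cohomology group of $C'$ is a
copy of $\F_p$ in degree $l-1$. The operators $\iota(g_j)$ vanish on this
group, because $H^{l-2}(C')=0$. Hence $C'$ is admissible, and (\ref{ineq})
gives
\begin{equation}\label{contr}
\dim H^i(Z;C)\leq\dim H^i(Z;C').
\end{equation}

On the other hand, the maps $H^{i-l}(Z;\F_p)\to H^i(Z;C)$ induced by
$\theta^{l/c}$ are injective, since after restriction to $x$ they become
multiplication by $\xi^{l/2}$. So the exact sequence of the cone gives
$\dim H^i(Z;C')=\dim H^i(Z;C)-1$ for $i\geq l$, which contradicts
(\ref{contr}). \qed

\begin{Corollary}\label{cor}
Let $M$ be a topological manifold with finitely generated integral
homology. Let $p$ be a prime greater than the right hand side of
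(\ref{bound}) and such that $H_*(M;\Z)$ has no $p$-torsion. Then no finite
$p$-group with a deep Heisenberg system of order $p$ acts faithfully on
$M$. This applies to:
\begin{itemize}
\item[a)] the groups $U_m(\Z/p)$, for $m\geq4$;
\item[b)] the Sylow $p$-subgroups of the untwisted finite Chevalley groups
of characteristic $p$ whose root system is irreducible and different from
$A_1$, $A_2$, $B_2$.
\end{itemize}
\end{Corollary}

{\sc Proof.} By (F1) a $p$-group acts trivially on $H^*(M;\Q)$, so the
first statement follows from Thm.~\ref{main}. For a) we use the system
(\ref{std}) in $U_4\subset U_m$.

For b), let $\rho$ be the highest root. The roots $\alpha$ with
$\langle\alpha,\rho^\vee\rangle=1$ are positive, and they form $h^\vee-2$
pairs $\{\alpha,\rho-\alpha\}$, where $h^\vee$ is the dual Coxeter number.
The sum of two such roots is a root only if they form a pair. Outside the
three excluded types there are at least two pairs, and $\rho$ has height at
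least 3. So we can choose non-simple roots $\alpha_1,\alpha_2$ in two
different pairs. We take $g_i$, $s_i$ and $g_3$ in the root subgroups of
$\alpha_i$, $\rho-\alpha_i$ and $\rho$ respectively. Since $p\geq5$,
Chevalley's commutator formula shows that they can be scaled so as to
satisfy (\ref{rel}), and that the root subgroups of the non-simple positive
roots lie in the derived group of the Sylow subgroup. \qed

\begin{Remark}\label{sharp}{\rm
The bound $m\geq4$ is sharp, by the construction of \cite{Za} and
\cite{CPS1}. Let ${\cal E}$ be a hermitian line bundle of degree $n$ on an
elliptic curve $T^2$. The group $U_3(\Z/n)$ acts on ${\cal E}$, lifting the
translations by the $n$-torsion points, and its centre acts by the $n$-th
roots of unity. So it acts freely on the sphere bundle of
${\cal E}\oplus{\cal E}^{-1}$, which is diffeomorphic to $T^2\times S^3$
for every $n$.}
\end{Remark}

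For smooth actions the assumption that $n$ is prime can be removed, at the
price of losing the explicit bound.

\begin{Theorem}\label{smooth}
Let $M$ be a compact smooth manifold. Then $U_4(\Z/n)$ is isomorphic to a
subgroup of ${\rm Diff}(M)$ for only finitely many $n$.
\end{Theorem}

Together with Rem.~\ref{sharp}, this gives:

\begin{Corollary}
Let $S$ be an infinite set of positive integers and let $m\geq1$. The
groups $U_m(\Z/n)$, $n\in S$, act smoothly and faithfully on a common
compact manifold if and only if $m\leq3$.
\end{Corollary}

{\sc Proof of Thm.~\ref{smooth}.} Suppose that $U_4(\Z/n)$ acts faithfully
on $M$ for all $n$ in an infinite set $S$. After the choice of an invariant
metric, it acts freely on the orthonormal frame bundle $X$ of $M$, whose
diffeomorphism type does not depend on the metric. Let $k=\dim X$ and
$N=(k+1)^2$, and let $t\geq1$ annihilate the torsion of $H^*(X;\Z)$.

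If a homeomorphism $g$ acts trivially on $H^*(X;\Z)$, the universal
coefficient sequence gives $(g-1)^2=0$ and $t(g-1)=0$ on $H^*(X;\Z/m)$, so
that $g^t$ acts trivially there. Hence by (F1) there is an integer
$r\geq1$, independent of $n$, such that the $r$-th power of every element
of $U_4(\Z/n)$ acts trivially on $H^*(X;\Z)$ and on all the groups
$H^*(X;\Z/m)$.

In the system (\ref{std}) we replace each $g_j$ by $g_j^{r^2}$, and we keep
$s_1,s_2$. The result is a Heisenberg system of order $n'=n/\gcd(n,r^2)$.
Its first two elements are commutators of $r$-th powers:
\[
1+r^2E_{24}=[1+rE_{23},\,1+rE_{34}],\qquad
1+r^2E_{13}=[1+rE_{12},\,1+rE_{23}].
\]
Put $m_n=n'/\gcd(n',N!)$ and $R_n=\Z/m_n$. Since $n'$ divides
$j\binom{n'}{j}$ for every $j$, condition (\ref{binom}) holds for $n'$ in
$R_n$. Let $V_n$ be the linear complex which Prop.~\ref{model} associates
with $C^*(X;R_n)$ and with this system. It has the following properties.

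\begin{itemize}
\item[(i)] If $v\in H^*(V_n)$ comes from $H^*(X;\Z)$, then $s_i^rv=v$ and
$te_iv=0$ for $i=1,2$. The second equality follows from Lemma~\ref{comm},
applied to the subgroup of $U_4(\Z/n)$ which acts trivially on $H^*(X;\Z)$.
\item[(ii)] There is a class $u_n\in K^0(V_n)$ with constant term
$1\in H^0(V_n)$ and with $b^{k+1}u_n=0$. Indeed $K^{-1}(V_n)=0$, so $u_n$
exists by (\ref{gysin}). As $Z$ acts freely on $X$, sequence (\ref{les})
shows that the nilpotent operator $z$ is injective on $K^i(V_n)$ for $i>k$,
so these groups vanish.
\end{itemize}

Both properties are preserved if we replace $V_n$ by a semifree resolution
over $\Lambda_{R_n}(e_1,e_2,e_3)\rtimes\Z^2$, and we do so. Fix a bounded
complex $P$ of finitely generated free abelian groups and a
quasi-isomorphism $P\to C^*(X;\Z)$. Since $V_n$ is now semifree over $R_n$,
the isomorphism of Prop.~\ref{model}, a) is represented by a homotopy
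equivalence $P\otimes R_n\to V_n$.

Let ${\cal R}=\prod_{n\in S}R_n$. The integers $m_n$ are unbounded, so
${\cal R}\otimes\Q\neq0$, and there is a homomorphism from ${\cal R}$ to a
field $\kappa$ of characteristic zero. Taking products in each degree, we
obtain a linear complex
\[
V=\kappa\otimes_{\cal R}\prod_{n\in S}V_n
\]
over $\kappa$. Homotopy equivalences are preserved by products and by
extension of scalars, and $\prod(P\otimes R_n)=P\otimes{\cal R}$. Hence
$H^*(V)=H^*(X;\Z)\otimes\kappa$.

Properties (i) and (ii) assert that certain elements are cocycles or
coboundaries, so they pass to $V$, coefficient by coefficient in the case
of (ii). By (i), the $s_i^r$'s act as the identity on $H^*(V)$ and
$e_1,e_2$ act as zero. The operators $e_1/r,\ e_2/r,\ e_3,\ s_1^r,\ s_2^r$
satisfy (\ref{linrel}), so Lemma~\ref{key} shows that $K^*(V)$ is a free
$\kappa[b]$-module. But by (ii) it contains a class which is annihilated by
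$b^{k+1}$ and whose constant term is $1\neq0$. This is a contradiction.
\qed

\begin{Remark}\label{last}{\rm
Both $s_1$ and $s_2$, and the relation $s_1s_2=s_2s_1$, enter in
(\ref{flat}). So our argument says nothing about the groups of order $p^4$
and class 3, such as the Sylow subgroups of type $B_2$, nor about groups
which merely have $U_4(\Z/n)$ as a quotient. In particular we make no claim
on the analogue of Guld's theorem for manifolds.}
\end{Remark}

\begin{thebibliography}{99}

\bibitem{AP} C.~Allday, V.~Puppe, {\em Cohomological methods in
transformation groups}, Cambridge University Press, 1993.

\bibitem{ABIM} L.~Avramov, R.-O.~Buchweitz, S.~Iyengar, C.~Miller, {\em
Homology of perfect complexes}, Adv. Math. 223 (2010).

\bibitem{Bl} A.~Blanchard, {\em Sur les vari\'et\'es analytiques
complexes}, Ann. Sci. \'Ecole Norm. Sup. 73 (1956).

\bibitem{Bo} A.~Borel et al., {\em Seminar on transformation groups}, Ann.
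of Math. Studies 46, Princeton, 1960.

\bibitem{Ca} G.~Carlsson, {\em On the homology of finite free
$(\Z/2)^n$-complexes}, Invent. Math. 74 (1983).

\bibitem{Cr} M.~Crainic, {\em On the perturbation lemma, and deformations},
arXiv:math/0403266.

\bibitem{CPS1} B.~Csik\'os, L.~Pyber, E.~Szab\'o, {\em Diffeomorphism
groups of compact 4-manifolds are not always Jordan}, arXiv:1411.7524.

\bibitem{CPS2} B.~Csik\'os, L.~Pyber, E.~Szab\'o, {\em Finite subgroups of
the homeomorphism group of a compact topological manifold are almost
nilpotent}, arXiv:2204.13375.

\bibitem{EN} J.~Eagon, D.~Northcott, {\em Ideals defined by matrices and a
certain complex associated with them}, Proc. Roy. Soc. London A 269 (1962).

\bibitem{FHT} Y.~F\'elix, S.~Halperin, J.-C.~Thomas, {\em Rational homotopy
theory}, Springer, 2001.

\bibitem{Gu} A.~Guld, {\em Finite subgroups of the birational automorphism
group are `almost' nilpotent of class at most two}, preprint, 2020.

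\bibitem{MS} L.~N.~Mann, J.~C.~Su, {\em Actions of elementary $p$-groups on
manifolds}, Trans. Amer. Math. Soc. 106 (1963).

\bibitem{Mu} I.~Mundet i Riera, {\em Non Jordan groups of diffeomorphisms
and actions of compact Lie groups on manifolds}, Transform. Groups 22
(2017).

\bibitem{Sz} D.~R.~Szab\'o, {\em Constructing highly symmetric compact
manifolds and algebraic varieties}, preprint, 2023.

\bibitem{Ta} J.~Tate, {\em Homology of Noetherian rings and local rings},
Illinois J. Math. 1 (1957).

\bibitem{Za} Yu.~G.~Zarhin, {\em Theta groups and products of abelian and
rational varieties}, Proc. Edinb. Math. Soc. 57 (2014).

\end{thebibliography}

\end{document}
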